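\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[margin=1.1in]{geometry}

\parskip=\medskipamount

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\GW}{{\mathbb{GW}}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\hL}{{\widehat{\mathbf L}}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cJ}{{\mathcal J}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\cofib}{cofibre}
\DeclareMathOperator{\fib}{fibre}
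\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ar}{Ar}
\DeclareMathOperator{\Pn}{Pn}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Or}{Or}

\title{On the Farrell--Jones conjecture in symmetric $L$-theory\\
and hermitian $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The hyperquadratic $L$-groups measure the difference between quadratic
and symmetric $L$-theory. We use Weiss' chain bundles to prove that, for
every group $G$ and every ring with involution $R$, the hyperquadratic
$L$-theory of $R[G]$ is assembled from the finite and infinite dihedral
subgroups of $G$. It follows that the Farrell--Jones conjecture in
symmetric $L$-theory is equivalent to the one in quadratic $L$-theory, and
that the conjecture in hermitian $K$-theory holds whenever those in
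$K$-theory and quadratic $L$-theory do. There is no hypothesis at the
prime $2$, either on $R$ or on $G$. We also calculate the lowest
hyperquadratic $L$-group of $\Z[G]$.
\end{abstract}

\section*{Introduction}

Forms over a group ring enter topology in two ways. Quadratic forms
give the surgery obstruction groups $L_*(R[G])$. Symmetric forms give the
groups $L^*(R[G])$ of Mishchenko \cite{M} and Ranicki \cite{R}, which
contain the signatures of manifolds and Poincar\'e complexes; $L^0$ is the
Witt group of hermitian forms. The symmetric groups need not be periodic,
and have a periodic version $L^{n+4*}=\varinjlim_kL^{n+4k}$. Each
kind of form also has its hermitian $K$-groups, or Grothendieck--Witt
groups $GW_*(R[G])$, the homotopy groups of the group completion of
the groupoid of nonsingular forms.

For infinite $G$ the main tool of calculation is assembly. A functor
$\bE$ from the orbit category $\Or(G)$ to spectra determines a homology
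theory $H^G_*(-;\bE)$ on $G$-CW complexes, with
$H^G_*(G/H;\bE)=\pi_*\bE(G/H)$ (Davis and L\"uck \cite{DL}). Let
$E_{vc}G$ be the classifying space for the virtually cyclic subgroups. The
conjecture of Farrell and Jones \cite{FJ} is that the assembly map
$$H^G_*(E_{vc}G;\bE)~\longrightarrow~\pi_*\bE(G/G)$$
is an isomorphism when $\bE(G/H)$ is the nonconnective $K$-theory of
$R[H]$, or its quadratic $L$-theory with decoration $\langle-\infty\rangle$.
Bartels and Reich \cite{BR} replaced $R$ by an additive category with
$G$-action. In this form both conjectures are known for hyperbolic groups,
finite-dimensional CAT(0) groups, virtually solvable groups, lattices in
virtually connected Lie groups and mapping class groups, and for all their
subgroups. See \cite{BLR}, \cite{BL}, \cite{Weg}, \cite{KLR}, \cite{BB}
and L\"uck's book \cite{Lu}.

Our subject is the same conjecture for symmetric $L$-theory and for
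hermitian $K$-theory. If $2$ is a unit in $R$, or is inverted in the
homotopy groups, then it is a formal consequence of the other two.
Weiss \cite{WeV} showed that the difference between quadratic and
\emph{visible} $L$-theory is a homology theory of $BG$. This accounts for
the symmetric $L$-groups when $G$ has no element of order $2$, since the
visible and symmetric theories then coincide. The $K$-theory conjecture
has been extended to localising invariants of stable $\infty$-categories by
Bunke, Kasprowski and Winges \cite{BKW}, and we understand that Winges has
been developing a hermitian counterpart of their controlled methods. But we
know of no proof in the literature of the symmetric or hermitian conjecture
for groups with $2$-torsion, even for $R=\Z$ and hyperbolic $G$.

We show that no further geometry is required.

\noindent{\bf Theorem A.}
{\it Let $G$ be any group, acting on any additive category with
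involution.

{\rm (i)} The assembly maps in quadratic, symmetric and periodic symmetric
$L$-theory, with decoration $\langle-\infty\rangle$, have equivalent
cofibres. If one of them is an isomorphism then so are the others.

{\rm (ii)} If the assembly maps in $K$-theory and quadratic $L$-theory are
isomorphisms, then so are the assembly maps in the nonconnective hermitian
$K$-theories of $\epsilon$-symmetric, of even and of $\epsilon$-quadratic
forms, for $\epsilon=\pm1$.}

\noindent In particular, all these conjectures are true for the groups
listed above.

The strategy comes from the calculation of ${\rm UNil}_*(\Z)$ by
Connolly and Ranicki \cite{CR}. They used the exact sequence
$$\dots\to L_n(A)\to L^n(A)\to\widehat L^n(A)\to L_{n-1}(A)\to\dots$$
together with the theorem of Weiss \cite{We}, which expresses the
hyperquadratic groups $\widehat L^*(A)$ in terms of a chain bundle $B$
whose homology is the Tate cohomology $\widehat H^*(\Z_2;A)$. For
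$A=\Z[x]$ the symmetric groups were known, and the chain bundle then gave the
quadratic ones. For $A=R[G]$ it is the quadratic groups which are
understood, and we run their argument in the opposite direction.

The involution of $R[G]$ interchanges $Rg$ and $Rg^{-1}$, so that only the
elements with $g^2=1$ contribute to the Tate cohomology. The hyperquadratic
groups are built from $B\otimes_AB$, which involves just two such elements
at a time. Call a subgroup \emph{dihedral} if it is generated by elements
$s,u$ with $s^2=u^2=1$. Thus the dihedral groups are the quotients of
$D_\infty=\Z_2*\Z_2$, including $\{1\}$ and $\Z_2$. Write $\hL$ for the
hyperquadratic $L$-spectrum, periodic or not.

\noindent{\bf Theorem B.}
{\it Let $G$ be any group, acting on any additive category with
involution. Let $X\to X'$ be a map of $G$-CW complexes which induces an
isomorphism $H_*(X^K;\F_2)\cong H_*(X'^K;\F_2)$ for each dihedral subgroup
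$K\subseteq G$. Then
$$H^G_*(X;\hL)~\cong~H^G_*(X';\hL)~.$$
In particular, the Farrell--Jones conjecture in hyperquadratic $L$-theory
holds for all groups.}

The pairs $(s,u)$ can be seen explicitly in the lowest dimension. Put
$$I~=~\{s\in G\,\vert\,s^2=1\}~,$$
and let $\cA(G)$ be the quotient of the set $I\times I$ by the equivalence
relation generated by
$$(s,u)\sim(gsg^{-1},gug^{-1})~~(g\in G)~,\qquad(s,u)\sim(u,s)~,\qquad
(s,u)\sim(s,usu)~.$$

\noindent{\bf Theorem C.}
{\it Give $\Z[G]$ the involution $\overline g=g^{-1}$. Its nonperiodic
hyperquadratic $L$-groups vanish in dimensions $\leqslant-2$, and
$\widehat L^{-1}(\Z[G])$ is naturally the $\F_2$-vector space with basis
$\cA(G)$.}

For $G=D_\infty$ this space is the cokernel of $\psi^2-1$ on $\F_2[x]$,
with $\psi^2$ the Frobenius map, which occurs in the calculation of
${\rm UNil}_2(\Z)$ in \cite{CR}. It follows that the infinite dihedral
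subgroups cannot be left out of Theorem B. The three relations are
familiar from Wolters' work \cite{Wo} on generalised Arf invariants.

Two further sources should be named. To study assembly we need Weiss'
theorem as a natural equivalence of spectra. Weiss and Williams \cite{WW}
obtained a version for spherical group rings. A version for all Poincar\'e
categories, in terms of real topological cyclic homology, was announced
by Harpaz, Nikolaus and Shah; see Dotto, Moi and Patchkoria \cite{DMP}, whose
calculations for spherical group rings also involve pairs of involutions.
We claim no novelty for that formula, but we prove the form which we use
(Theorem \ref{weiss}). Secondly, our use of the bar construction is modelled
on the proof by L\"uck, Reich, Rognes and Varisco \cite{LRRV} that
topological Hochschild homology is assembled from cyclic subgroups.

The paper is arranged as follows.

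In \S1 we set up the spectra, give three rules for calculating with chain
bundles, and prove the natural form of Weiss' theorem.

In \S2 we apply the rules to group rings, and obtain Theorem B and then
Theorem A.

In \S3 we prove Theorem C, and work it out for the dihedral groups.

\section{Chain bundles. The theorem of Weiss for spectra.}

\subsection{Poincar\'e categories}

We use the language of \cite{C1}, \cite{C2}. Limits and colimits are
meant in the homotopy sense, and $\hom$ denotes a mapping spectrum.

A \emph{Poincar\'e category} $(\cC,\Phi)$ is a small stable
$\infty$-category $\cC$ with a reduced $2$-excisive functor $\Phi$ from
$\cC^{op}$ to spectra, whose cross effect is $\hom(X,DY)$ for a duality
$D:\cC^{op}\simeq\cC$. A form $q\in\Omega^\infty\Phi(X)$ has an underlying
map $q_\sharp:X\to DX$. If this is an equivalence then $(X,q)$ is a
\emph{Poincar\'e object}. These make up a space $\Pn(\cC,\Phi)$. A
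\emph{cobordism} of Poincar\'e objects $P,P'$ is a diagram
$P\leftarrow W\to P'$, with a path between the two induced forms on $W$,
such that the resulting square
\begin{equation}\label{cob}
\begin{CD}
W@>>>P\simeq DP\\
@VVV @VVV\\
P'\simeq DP'@>>>DW
\end{CD}
\end{equation}
is cartesian. The $L$-spectrum has
$$\Omega^\infty\bL(\cC,\Phi)~=~\vert\Pn\rho_\bullet(\cC,\Phi)\vert~.$$
Here $\rho_n(\cC,\Phi)$ is the category of diagrams in $\cC$ indexed by the
faces of $\Delta^n$, with the limit of $\Phi$ over the faces as quadratic
functor. The group $\pi_0\bL(\cC,\Phi)$ consists of the cobordism classes
of Poincar\'e objects.

There is a natural cofibre sequence
\begin{equation}\label{lin}
\Phi^q(X)~=~\hom(X,DX)_{h\Z_2}\longrightarrow\Phi(X)
\overset{\lambda}{\longrightarrow}\Lambda(X)
\end{equation}
with $\Lambda$ an exact functor, the \emph{linear part} of $\Phi$.
The pair $(\cC,\Phi^q)$ is a Poincar\'e category with the same duality.

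\begin{defn}
The \emph{hyperquadratic} (or normal) \emph{$L$-spectrum} is
$$\hL(\cC,\Phi)~=~\cofib\big(\bL(\cC,\Phi^q)\to\bL(\cC,\Phi)\big)~.$$
\end{defn}

Let $\Ar(\cC)$ be the category of arrows $j:X\to Y$, and write $Z$ for the
cofibre of $j$. The \emph{metabolic category} of $(\cC,\Phi)$ is
$\Ar(\cC)$ with
\begin{equation}\label{met}
\Phi_{met}(j)~=~\cofib(\Phi(Z)\to\Phi(Y))~\simeq~
\Phi(X)\times_{\hom(X,DX)}\hom(Y,DX)~.
\end{equation}
The dual of $j$ is $Dj:DY\to DX$, and a form on $j$ is Poincar\'e if and
only if its component $Y\to DX$ is an equivalence. This is the algebraic
Thom construction (\cite{C1}, \S\S2.3, 2.4, where the indexing of
metabolic categories differs by a shift).

A sequence of Poincar\'e categories
\begin{equation}\label{PV}
(\cC',\Phi')\overset{i}{\longrightarrow}(\cC,\Phi)
\overset{p}{\longrightarrow}(\cC'',\Phi'')
\end{equation}
is \emph{split Poincar\'e--Verdier} if $p$ has fully faithful adjoints on
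both sides, $i$ is the inclusion of its kernel, $\Phi'$ is the restriction
of $\Phi$, and $\Phi''$ is the left Kan extension of $\Phi$. The last
condition says that $\Phi''$ is the composite of $\Phi$ with the left adjoint
of $p$. We call a functor $\bE$ from Poincar\'e categories to spectra
\emph{bordism invariant} if it takes these sequences to cofibre sequences
and vanishes on metabolic categories.

\begin{prop}\label{bord} {\rm(\cite{C2}, \S\S3.5, 3.6, 4.4)}
The functor $\bL$ is bordism invariant. If $\bE,\bE'$ are bordism invariant
then:
\begin{itemize}
\item[\rm(i)] $\pi_n\bE(\cC,\Phi)\cong\pi_0\bE(\cC,\Sigma^{-n}\Phi)$,
naturally in $\bE$;
\item[\rm(ii)] all the structure maps of the simplicial spectrum
$\bE\rho_\bullet(\cC,\Phi)$ are equivalences;
\item[\rm(iii)] every natural transformation
$\Omega^\infty\bE\to\Omega^\infty\bE'$ is induced by a natural
transformation $\bE\to\bE'$.
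\end{itemize}
\end{prop}

The replacement of $\Phi$ by $\Phi^q$ commutes with restriction along
exact functors and with finite limits of quadratic functors. It therefore
preserves the sequences (\ref{PV}), and commutes with $\rho_n$ and with
the metabolic construction. In particular $\hL$ is bordism invariant.

\subsection{The classical theories}\label{classical}

Let $\A$ be an additive category with involution $x\mapsto x^*$. We regard
the sign $\epsilon$ as part of the involution. Let $\cC(\A)$ be the stable
$\infty$-category of finite chain complexes in $\A$. An exact functor from
$\cC(\A)^{op}$ to spectra amounts to an additive functor on $\A^{op}$.

The functor $\Phi^s(X)=\hom(X,DX)^{h\Z_2}$ has linear part
$\Lambda^s(X)=\hom(X,DX)^{t\Z_2}$. For $m\in\Z\cup\{-\infty\}$ let
$\Lambda^m$ be the exact functor with
$$\Lambda^m(x)~=~\tau_{\geqslant m}\big(\Hom_\A(x,x^*)^{t\Z_2}\big)
\qquad(x\in\A)~.$$
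The pullback $\Phi^m=\Phi^s\times_{\Lambda^s}\Lambda^m$ is a Poincar\'e
structure with linear part $\Lambda^m$, natural in $\A$ (\cite{C1}, \S4.2).
We write $\bL^q(\A)$, $\bL^{(m)}(\A)$, $\hL^{(m)}(\A)$ for the associated
spectra.

The spectrum $\bL^q(\A)$ is the usual quadratic $L$-spectrum. For the
category of f.g.\ projective modules over a ring $A$ it is shown in
\cite{C3} that
$$\pi_n\bL^{(0)}~=~L^n(A)~,\qquad\pi_n\bL^{(-\infty)}~=~L^{n+4*}(A)~.$$
The nonperiodic and periodic hyperquadratic spectra of the Introduction
are $\hL^{(0)}$ and $\hL^{(-\infty)}$.

The Farrell--Jones conjecture concerns the versions $\KK$, $\LL$, $\GW$ of
$K$-, $L$- and Grothendieck--Witt theory which take account of the lower
$K$-groups. We need the following facts about them (\cite{C2}, \cite{C4}
and \cite{CHN}, \S2). There is a natural cofibre sequence
\begin{equation}\label{fund}
\KK(\A)_{h\Z_2}\longrightarrow\GW^{(m)}(\A)\longrightarrow\LL^{(m)}(\A)~.
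\end{equation}
The spectrum $\LL^q$ is quadratic $L$-theory with decoration
$\langle-\infty\rangle$, and $\LL^{(0)}$, $\LL^{(-\infty)}$ are the symmetric
theories with this decoration. The cofibre of $\bL\to\LL$ is naturally that
of $\mathbf K^{t\Z_2}\to\KK^{t\Z_2}$, with $\mathbf K$ connective $K$-theory.
As this depends only on the duality, there is a natural cofibre sequence
\begin{equation}\label{decor}
\LL^q(\A)\longrightarrow\LL^{(m)}(\A)\longrightarrow\hL^{(m)}(\A)~.
\end{equation}
Finally, for a ring $A$ and $m=0,1,2$, the groups $\pi_n\GW^{(m)}$ with
$n\geqslant0$ are the classical hermitian $K$-groups of
$\epsilon$-symmetric, even and $\epsilon$-quadratic forms on f.g.\
projective $A$-modules, by the theorem of Hebestreit and Steimle \cite{HS}.

\subsection{The twisted $Q$-spectrum}

Return to an arbitrary Poincar\'e category $(\cC,\Phi)$. The exact functor
$\Lambda$ is represented by an ind-object $B\in\Ind(\cC)$, which we call the
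\emph{chain bundle} of $\Phi$. For $\Phi^s$ over a ring it is Weiss'
universal chain bundle. Let $\cJ$ be the category of pairs $(Y,\gamma)$
with $Y\in\cC$ and $\gamma:Y\to B$, that is
$\gamma\in\Omega^\infty\Lambda(Y)$. It has finite colimits, so is filtered,
and $B=\colim_{\cJ}Y$.

\begin{defn}\label{Q}
Put
$$\bS(\cC,\Phi)~=~\colim_{(Y,\gamma)\in\cJ}\Phi(DY)~,\qquad
\bT(\cC,\Phi)~=~\colim_{(Y,\gamma)\in\cJ}\Lambda(DY)~.$$
Let $\lambda:\bS\to\bT$ be induced by (\ref{lin}), and let $\mu:\bS\to\bT$
be induced by
$$\Phi(DY)\longrightarrow\hom(DY,Y)\overset{\gamma}{\longrightarrow}
\hom(DY,B)=\Lambda(DY)~;~q\mapsto q_\sharp^*\gamma~.$$
The \emph{twisted $Q$-spectrum} is $\bQ=\fib(\lambda-\mu:\bS\to\bT)$.
\end{defn}

All of this is functorial in $(\cC,\Phi)$. The map $\lambda-\mu$ plays the
part of the map $J_\beta$ in \cite{CR}.

\begin{defn}
A \emph{normal object} $(Y,\gamma,q,h)$ consists of $(Y,\gamma)\in\cJ$,
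a form $q\in\Omega^\infty\Phi(DY)$, and a path $h$ from $\lambda(q)$ to
$q_\sharp^*\gamma$. Let $\Nm(\cC,\Phi)$ be the space of normal objects. The
\emph{image} of $(Y,\gamma,q,h)$ under a morphism
$g:(Y,\gamma)\to(Y',\gamma')$ of $\cJ$ is $(Y',\gamma',(Dg)^*q,(Dg)^*h)$.
\end{defn}

Since $\Omega^\infty$ commutes with fibres and filtered colimits,
$\Omega^\infty\bQ$ is the colimit over $\cJ$ of the spaces of pairs $(q,h)$.
The colimit of the same spaces over the maximal subgroupoid of $\cJ$ is
$\Nm$. We thus have a natural map
\begin{equation}\label{nm}
\Nm(\cC,\Phi)\longrightarrow\Omega^\infty\bQ(\cC,\Phi)~,
\end{equation}
and $\pi_0\bQ$ is the quotient of $\pi_0\Nm$ obtained by identifying each
normal object with its images.

\subsection{Rules for calculating $\bS$ and $\bT$}\label{rules}

The symmetric pairing $\langle Y,Y'\rangle=\hom(DY,Y')$ on $\cC$ extends
to a pairing on $\Ind(\cC)$ which preserves colimits in each variable. Then
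$\langle Y,B\rangle=\Lambda(DY)$, so that
$$\bT(\cC,\Phi)~=~\langle B,B\rangle~.$$
Let $\Z_2$ act on $\bT$ by transposition. Over a ring $A$ the pairing is
the derived tensor product over $A$, with the involution used to change
sides.

\noindent A) {\it There is a natural cofibre sequence
$$\bT_{h\Z_2}\longrightarrow\bS\overset{\lambda}{\longrightarrow}\bT~,$$
and the composite $\bT\to\bT_{h\Z_2}\to\bS\overset{\mu}{\to}\bT$ is the sum
of the identity and the transposition.}

\noindent{\it Proof of A).} The diagonal $\cJ\to\cJ\times\cJ$ is cofinal,
because $\cJ$ is filtered. So the maps
$\gamma:\langle Y,Y\rangle\to\langle Y,B\rangle$ induce an equivalence
$\colim_\cJ\langle Y,Y\rangle\simeq\langle B,B\rangle$. The cofibre
sequence is the colimit of (\ref{lin}) for $X=DY$. Under the same
equivalence $\mu$ is the colimit of the maps $\Phi(DY)\to\langle
Y,Y\rangle$, which restrict to the norm on $\langle Y,Y\rangle_{h\Z_2}$.
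\hfill$\square$

\noindent B) {\it The functors $\bT$, $\bS$ and $\bQ$ are bordism invariant.}

\noindent{\it Proof of B).} By A) it is enough to consider $\bT$. An exact
functor $F$ which preserves the dualities induces an adjoint pair
$F_!\dashv F^*$ on ind-objects, and
\begin{equation}\label{proj}
\langle F_!M,M'\rangle~\simeq~\langle M,F^*M'\rangle~.
\end{equation}
Indeed both sides preserve colimits in $M$, and for compact $M$ both are
$\hom(FDM,M')$.

In a sequence (\ref{PV}) the chain bundles are $B'=i^*B$ and $B''=p_!B$.
The counit and unit form a cofibre sequence
$$i_!B'\longrightarrow B\longrightarrow p^*B''$$
in $\Ind(\cC)$. Pair it with $B$. By (\ref{proj}) the result is a cofibre
sequence
$$\langle B',B'\rangle\longrightarrow\langle B,B\rangle\longrightarrow
\langle B'',B''\rangle~,$$
whose maps are $\bT(i)$ and $\bT(p)$.

By (\ref{met}) the linear part of $\Phi_{met}$ sends $X\to Y$ to
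$\Lambda(X)$. Its chain bundle is therefore the arrow $B\to0$, a filtered
colimit of arrows $Y\to0$. Now
$$\langle(Y\to0),(Y'\to0)\rangle~=~\hom\big((0\to DY),(Y'\to0)\big)~=~0~,$$
so that $\bT$ vanishes on metabolic categories.\hfill$\square$

\noindent C) {\it Suppose given a set of objects $z$ which generates $\cC$.
Then $\bT(\cC,\Phi)$ is the realization of a simplicial spectrum with
$$V_p~=~\bigvee_{z_0,\dots,z_p}\Lambda(Dz_0)\wedge\hom(z_0,z_1)\wedge\dots
\wedge\hom(z_{p-1},z_p)\wedge\Lambda(z_p)~.$$
This is natural for Poincar\'e functors which take generators to generators.}

\noindent{\it Proof of C).} The category $\Ind(\cC)$ is that of right
modules over the full spectral subcategory on the generators (Schwede and
Shipley \cite{SS}), and $B$ is the module $z\mapsto\Lambda(z)$. The functor
$\langle-,B\rangle$ preserves colimits, so it is the derived tensor product
with the left module $z\mapsto\langle z,B\rangle=\Lambda(Dz)$. The simplicial
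spectrum $V_\bullet$ is the two-sided bar construction for this tensor
product.\hfill$\square$

\subsection{Normal objects and hyperquadratic $L$-theory}

\begin{thm}\label{weiss}
There is a cofibre sequence of spectra, natural in $(\cC,\Phi)$,
$$\hL(\cC,\Phi)\longrightarrow\bS(\cC,\Phi)
\overset{\lambda-\mu}{\longrightarrow}\bT(\cC,\Phi)~.$$
\end{thm}

The proof follows Weiss \cite{We}. It begins with Ranicki's
correspondence between normal complexes and (symmetric, quadratic)
Poincar\'e pairs. Let $\Rel(\cC,\Phi)$ be the category $\Ar(\cC)$ with the
quadratic functor
$$\Phi_{rel}(j:X\to Y)~=~\cofib(\Phi^q(Z)\to\Phi(Y))~.$$
The fibre of $\Phi_{rel}\to\Phi_{met}$ is the exact functor $\Lambda(Z)$.
So $\Rel(\cC,\Phi)$ is a Poincar\'e category, with the metabolic duality.

\begin{lem}\label{rel}
There are natural equivalences
$$\bL\Rel(\cC,\Phi)~\simeq~\hL(\cC,\Phi)~,\qquad
\Pn\Rel(\cC,\Phi)~\simeq~\Nm(\cC,\Phi)~.$$
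\end{lem}

\begin{proof}
The functors $X\mapsto1_X$ and $j\mapsto Z$ give the rows of a commutative
diagram
$$\begin{CD}
(\cC,\Phi^q)@>>>(\Ar(\cC),\Phi^q_{met})@>>>(\cC,\Sigma\Phi^q)\\
@VVV @VVV @|\\
(\cC,\Phi)@>>>(\Ar(\cC),\Phi_{rel})@>>>(\cC,\Sigma\Phi^q)~.
\end{CD}$$
The left adjoint of $j\mapsto Z$ sends $Z$ to $\Sigma^{-1}Z\to0$, and on this
arrow both middle quadratic functors take the value $\Sigma\Phi^q(Z)$. Thus
the rows are split Poincar\'e--Verdier, and $\bL$ takes the left square to
a pushout. As $\bL$ vanishes on metabolic categories, we have the first
equivalence.

The fibres of $\Phi_{rel}(j)\to\Phi_{met}(j)$ and of the map of linear parts
$\Lambda(Y)\to\Lambda(X)$ are both $\Lambda(Z)$. Hence
$$\Phi_{rel}(j)~\simeq~\Phi_{met}(j)\times_{\Lambda(X)}\Lambda(Y)~.$$
By (\ref{met}), a form on $j$ is therefore a triple
\begin{equation}\label{triple}
q\in\Omega^\infty\Phi(X)~,\qquad b:Y\to DX~,\qquad
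\gamma\in\Omega^\infty\Lambda(Y)
\end{equation}
with paths $q_\sharp\simeq bj$ and $\lambda(q)\simeq j^*\gamma$. It is
Poincar\'e exactly when $b$ is an equivalence. In that case $b$ identifies
$X$ with $DY$, the first path identifies $j$ with $q_\sharp$, and the
remaining data are those of a normal object.
\end{proof}

\begin{lem}\label{image}
A normal object is cobordant in $\Rel(\cC,\Phi)$ to each of its images.
\end{lem}

\begin{proof}
Consider the image of $(Y,\gamma,q,h)$ under $g:(Y,\gamma)\to(Y',\gamma')$.
We may take $\gamma=g^*\gamma'$. The two Poincar\'e objects $P,P'$ are the
outer columns of
$$\begin{CD}
DY@<Dg<<DY'@>1>>DY'\\
@Vq_\sharp VV @Vq_\sharp Dg VV @VVgq_\sharp DgV\\
Y@<1<<Y@>g>>Y'~.
\end{CD}$$
Let $W$ be the middle column. In the notation of (\ref{triple}), the forms
on $P$ and $P'$ both pull back to $((Dg)^*q,\,g,\,g^*\gamma')$ on $W$. In both
cases the first path is the canonical identification
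$((Dg)^*q)_\sharp\simeq gq_\sharp Dg$ and the second is $(Dg)^*h$.

It remains to see that the square (\ref{cob}) is cartesian, which can be
checked on the sources and on the targets of the arrows. The duality
interchanges sources and targets. The map $W\to P'$ is an equivalence on
sources, so that $P'\to DW$ is an equivalence on targets. The map $W\to P$ is
an equivalence on targets, so that $P\to DW$ is an equivalence on sources.
Each of the two squares thus has a pair of parallel equivalences, and is
cartesian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weiss}]
The construction $\Rel$ commutes with $\rho_n$, since $\Phi\mapsto\Phi^q$
and cofibres do. From Lemma \ref{rel} and (\ref{nm}) we get natural maps
$$\Omega^\infty\hL(\cC,\Phi)~\simeq~\vert\Nm\rho_\bullet(\cC,\Phi)\vert
\longrightarrow\vert\Omega^\infty\bQ\rho_\bullet(\cC,\Phi)\vert
\longleftarrow\Omega^\infty\bQ(\cC,\Phi)~.$$
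The last is an equivalence, by Rule B) and Proposition \ref{bord} (ii).
Proposition \ref{bord} (iii) now gives a natural transformation $\hL\to\bQ$.

On $\pi_0$ it sends the cobordism class of a normal object to its class in
$\pi_0\bQ$. By the description of $\pi_0\bQ$ following (\ref{nm}) this is
surjective, and by Lemma \ref{image} it is injective. This holds for every
Poincar\'e category, and in particular for each $(\cC,\Sigma^{-n}\Phi)$. So
$\hL\to\bQ$ is an equivalence, by Proposition \ref{bord} (i).
\end{proof}

\section{Group rings and the proofs of Theorems A and B.}

\subsection{Coefficients and assembly}

In this section $G$ is a group and $\A$ is an additive category with
involution, on which $G$ acts by functors commuting with the involution.

\begin{defn} (Bartels and Reich \cite{BR})
For a $G$-set $T$ let $\A[T]$ be the additive category whose objects are the
finite sums of symbols $x_t$ ($x\in\A$, $t\in T$), with
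\begin{equation}\label{hom}
\Hom(x_t,y_{t'})~=~\bigoplus_{g\in G,~gt=t'}\Hom_\A(gx,y)~.
\end{equation}
The composite of $a:gx\to y$ and $b:hy\to z$ is $b\circ h(a):hgx\to z$. The
involution sends $x_t$ to $(x^*)_t$, and sends $a:gx\to y$ to
$g^{-1}(a^*):g^{-1}y^*\to x^*$. A $G$-map $f:T\to T'$ induces the functor
$x_t\mapsto x_{f(t)}$, which is an inclusion of summands on (\ref{hom}).
\end{defn}

If $\A$ is the category of f.g.\ free $R$-modules with trivial action then
$\A[G/H]$ is equivalent to the category of f.g.\ free $R[H]$-modules.
Crossed products and orientation characters are covered by other choices
of $\A$ (Bartels and L\"uck \cite{BL2}).

Applying any of the functors of \S1 to $\A[T]$ gives a functor $\bE$ on
$\Or(G)$, for which we keep the same name. For a $G$-CW complex $X$ the
groups $H^G_*(X;\bE)$ are the homotopy groups of the coend
$$\mathbf H^G(X;\bE)~=~\int^{G/H\in\Or(G)}X^H_+\wedge\bE(G/H)~.$$
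This is exact and preserves colimits as a functor of $\bE$. For a subgroup
$K$ the functor $T\mapsto T^K$ is corepresented by $G/K$. So for any spectrum
$W$ the Yoneda lemma gives
\begin{equation}\label{yoneda}
\mathbf H^G(X;\,T\mapsto T^K_+\wedge W)~\simeq~X^K_+\wedge W~,
\end{equation}
naturally in $X$.

\subsection{The chain bundle of a group ring}

Fix $m\in\Z\cup\{-\infty\}$, and let $\Lambda_T$ be the linear part of
$\Phi^m$ on $\cC(\A[T])$. Recall that $I=\{s\in G\,\vert\,s^2=1\}$. For $s\in
I$ the duality acts as an involution on $\Hom_\A(sx,x^*)$. Put
$$\Lambda_s(x)~=~\tau_{\geqslant m}\big(\Hom_\A(sx,x^*)^{t\Z_2}\big)~.$$
This spectrum does not depend on $T$. Its homotopy groups are zero or Tate
cohomology groups of $\Z_2$, and so are annihilated by $2$.

\begin{lem}\label{tate}
There is an equivalence, natural in the pointed $G$-set $(T,t)$,
$$\bigvee_{s\in I,~st=t}\Lambda_s(x)~\simeq~\Lambda_T(x_t)~.$$
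\end{lem}

\begin{proof}
The duality involution on
$$\Hom(x_t,x_t^*)~=~\bigoplus_{gt=t}\Hom_\A(gx,x^*)$$
takes the summand indexed by $g$ to the summand indexed by $g^{-1}$. Those
with $g\in I$ are $\Z_2$-submodules, and their inclusions define the natural
map. The remaining summands are interchanged in pairs. They form an induced
$\Z_2$-module, which has no Tate cohomology. Since Tate cohomology commutes
with direct sums of modules, the map is an isomorphism on homotopy groups.
\end{proof}

Apply Rule \ref{rules} C) to the generators $x_t$ of $\cC(\A[T])$. The
result is a simplicial object $V_\bullet$ in the category of functors from
$\Or(G)$ to spectra, with realization $\bT$.

\begin{prop}\label{bar}
Each functor $V_p$ is a wedge of functors
$$T~\mapsto~T^K_+\wedge W$$
in which $K\subseteq G$ is a dihedral subgroup and $W$ is a spectrum with
$W[1/2]\simeq0$.
\end{prop}

\begin{proof}
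The spectrum $V_p(T)$ is the wedge, over $x_0,\dots,x_p\in\A$ and
$t_0,\dots,t_p\in T$, of
$$\Lambda_T((x_0^*)_{t_0})\wedge\Hom((x_0)_{t_0},(x_1)_{t_1})\wedge\dots
\wedge\Hom((x_{p-1})_{t_{p-1}},(x_p)_{t_p})\wedge\Lambda_T((x_p)_{t_p})~,$$
with abelian groups standing for their Eilenberg--MacLane spectra. Expand the
inner factors by (\ref{hom}) and the outer factors by Lemma \ref{tate}. A
summand is then specified by
$$\omega~=~(x_0,\dots,x_p;\,g_1,\dots,g_p;\,s,u)\qquad(g_i\in G,~s,u\in I)$$
together with points $t_i\in T$ such that
\begin{equation}\label{points}
st_0=t_0~,\qquad g_it_{i-1}=t_i~~(1\leqslant i\leqslant p)~,\qquad ut_p=t_p~.
\end{equation}
The summand itself is
$$W_\omega~=~\Lambda_s(x_0^*)\wedge\Hom_\A(g_1x_0,x_1)\wedge\dots\wedge
\Hom_\A(g_px_{p-1},x_p)\wedge\Lambda_u(x_p)~.$$
It depends only on $\omega$, and $W_\omega[1/2]\simeq0$ because this is true
of its first factor.

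Put $g=g_p\cdots g_1$. A solution of (\ref{points}) is determined by
$t_0$, which may be any point fixed by both $s$ and $g^{-1}ug$. So if
$K_\omega$ is the dihedral subgroup generated by these two elements then
$$V_p(T)~\simeq~\bigvee_\omega T^{K_\omega}_+\wedge W_\omega~.$$
Both expansions are natural: a map $f:T\to T'$ takes the copy of $W_\omega$
indexed by $t_0$ identically to the copy indexed by $f(t_0)$. Hence this is an
equivalence of functors.
\end{proof}

We shall not need to know how the face maps of $V_\bullet$ act on this
decomposition.

\subsection{The proof of Theorem B}

We prove the theorem for every $\hL^{(m)}$. Let $X\to X'$ be as in its
statement. Say that a functor $\bE$ on $\Or(G)$ is \emph{good} if
$\mathbf H^G(X;\bE)\to\mathbf H^G(X';\bE)$ is an equivalence. Colimits of good
functors are good, and if two terms of a cofibre sequence are good then so is
the third.

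Let $K$ be dihedral, and let $C$ be the cofibre of
$\Sigma^\infty X^K_+\to\Sigma^\infty X'^K_+$. The spectrum $C/2$ is bounded
below and has no integral homology, by hypothesis. It is therefore
contractible, which means that $C\simeq C[1/2]$. If $W[1/2]\simeq0$ then
$$C\wedge W~\simeq~C\wedge W[1/2]~\simeq~0~.$$
By (\ref{yoneda}) the functor $T\mapsto T^K_+\wedge W$ is good.

Proposition \ref{bar} now shows that each $V_p$ is good. So are the colimits
$\bT=\vert V_\bullet\vert$ and $\bT_{h\Z_2}$. By Rule \ref{rules} A) the
functor $\bS$ is good, and by Theorem \ref{weiss} so is $\hL^{(m)}$.

Finally, a dihedral group $K$ is virtually cyclic, so that $(E_{vc}G)^K$ is
contractible. The result therefore applies to the map from $E_{vc}G$ to a
point.\hfill$\square$

\subsection{The proof of Theorem A}

For a $G$-CW complex $X$ write
$$\mathbf C(X;\bE)~=~\cofib\big(\mathbf H^G(X;\bE)\to\bE(G/G)\big)~.$$
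Theorem A is the case $X=E_{vc}G$ of the next result, with $m=0,-\infty$ for
(i) and $m=0,1,2$ for (ii).

\begin{thm}\label{main}
Suppose that $X^K$ has the $\F_2$-homology of a point for every dihedral
subgroup $K\subseteq G$. Then for each $m\in\Z\cup\{-\infty\}$ the
symmetrization map is an equivalence
$$\mathbf C(X;\LL^q)~\simeq~\mathbf C(X;\LL^{(m)})~,$$
and there is a cofibre sequence
$$\mathbf C(X;\KK)_{h\Z_2}\longrightarrow\mathbf C(X;\GW^{(m)})
\longrightarrow\mathbf C(X;\LL^q)~.$$
\end{thm}

\begin{proof}
The functor $\mathbf C(X;-)$ is exact and commutes with homotopy orbits, and
we have just shown that $\mathbf C(X;\hL^{(m)})\simeq0$. Apply it to
(\ref{decor}) for the first assertion, and then to (\ref{fund}) for the second.
\end{proof}

Other choices of $X$ are also of use. If $G$ has no subgroup isomorphic to
$D_\infty$ one may take the classifying space for proper actions. One may
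also take any $G$-tree in which every two involutions have a common fixed
vertex. For such a splitting of $G$, the failure of the Mayer--Vietoris
sequence is the same in symmetric as in quadratic $L$-theory. The simplest
choice is $X=EG$:

\begin{cor}
Let $G$ be a torsion-free group which satisfies the Farrell--Jones
conjectures in $K$-theory and quadratic $L$-theory, and let $R$ be a regular
noetherian ring with involution. Extend the involution to $R[G]$ by
$\overline g=g^{-1}$. Then for each $m$
$$BG_+\wedge\GW^{(m)}(R)~\simeq~\GW^{(m)}(R[G])~.$$
\end{cor}

\begin{proof}
Under these hypotheses the two conjectures say that $\mathbf C(EG;\KK)$ and
$\mathbf C(EG;\LL^q)$ vanish (see \cite{Lu}). The only dihedral subgroup is
$\{1\}$, so Theorem \ref{main} applies to $EG$.
\end{proof}

\subsection{Coefficients in a Poincar\'e category}

An action of $G$ on an arbitrary Poincar\'e category gives a functor
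$G/H\mapsto(\cC,\Phi)_{hH}$ on $\Or(G)$, by forming homotopy orbits among
Poincar\'e categories. Starting from a ring, this produces the visible
structure on $R[H]$. It does not produce the symmetric structure, since the
summands with $s\neq1$ in Lemma \ref{tate} are absent. For these coefficients
the same method extends the theorems of Weiss \cite{WeV} and of Weiss and
Williams \cite{WW}.

\begin{prop}
The natural map $\hL(\cC,\Phi)_{hG}\to\hL((\cC,\Phi)_{hG})$ is an equivalence.
Hence the cofibre of the Farrell--Jones assembly map for
$G/H\mapsto\LL((\cC,\Phi)_{hH})$ is unchanged when $\Phi$ is replaced by
$\Phi^q$.
\end{prop}

\begin{proof}
Let $\iota:\cC\to\cC_{hG}$ be the canonical functor. The quadratic functor of
a colimit is the colimit of the left Kan extensions, and the same is true of
its linear part (\cite{C1}, \S\S1.4, 6.1). So the chain bundle of
$(\cC,\Phi)_{hG}$ is $B_G=(\iota_!B)_{hG}$. As $\iota^*\iota_!B$ is the
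induced $G$-object $\bigoplus_ggB$, we have $\iota^*B_G\simeq B$. By
(\ref{proj})
$$\langle B_G,B_G\rangle~\simeq~\langle\iota_!B,B_G\rangle_{hG}~\simeq~
\langle B,B\rangle_{hG}~.$$
This is the first assertion for $\bT$. It follows for $\bS$ by Rule
\ref{rules} A), and for $\hL$ by Theorem \ref{weiss}. Applying it to all
subgroups gives $\mathbf H^G(X;\hL)\simeq(X_+\wedge\hL(\cC,\Phi))_{hG}$, so
that $\mathbf C(X;\hL)\simeq0$ for every contractible $X$. The second
assertion follows as in Theorem \ref{main}.
\end{proof}

This is only a reduction. We do not prove the quadratic conjecture with
coefficients in an arbitrary stable $\infty$-category.

\section{The lowest group and the proof of Theorem C.}

\subsection{The calculation of $\widehat L^{-1}(\Z[G])$}

Take $A=\Z[G]$ with $\overline g=g^{-1}$, $\epsilon=1$ and $m=0$. By
definition $\widehat L^n(A)=\pi_n\hL^{(0)}$, for all $n\in\Z$. The chain bundle
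$B$ is connective, with
$$\pi_0B~=~\widehat H^0(\Z_2;A)~=~\F_2[I]~.$$
An element $a\in A$ acts on this by $y\mapsto ay\overline a$, so that $G$ acts
on $I$ by conjugation. Therefore $\bT$ is connective, and
$$\pi_0\bT~=~\F_2[I]\otimes_{\Z[G]}\F_2[I]~=~\F_2[(I\times I)/G]~.$$
By Rule \ref{rules} A) the spectrum $\bS$ is connective too. Theorem
\ref{weiss} gives $\widehat L^n(A)=0$ for $n\leqslant-2$, and
\begin{equation}\label{coker}
\widehat L^{-1}(A)~=~{\rm coker}(\lambda-\mu:\pi_0\bS\to\pi_0\bT)~.
\end{equation}

To find generators of $\pi_0\bS$, use the exact sequence from the same rule:
$$\pi_0\bT\overset{\tau}{\longrightarrow}\pi_0\bS
\overset{\lambda}{\longrightarrow}\pi_0\bT\longrightarrow0~.$$
Given $s,u\in I$, let $Y=A$, let $\gamma:Y\to B$ represent $s$, and let $q$
be the hermitian form on $DY=A$ with matrix $(u)$. These define an element
$[s,u]\in\pi_0\bS$. In $\pi_0\Lambda(DY)=\F_2[I]$ we have $\lambda(q)=u$ and
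$q_\sharp^*\gamma=usu$. Thus
$$\lambda[s,u]~=~s\otimes u~,\qquad\mu[s,u]~=~s\otimes usu~.$$
The elements $\lambda[s,u]$ generate $\pi_0\bT$. It follows that $\pi_0\bS$ is
generated by the $[s,u]$ and the $\tau(s\otimes u)$. On the latter
$$\lambda\tau(s\otimes u)~=~0~,\qquad
\mu\tau(s\otimes u)~=~s\otimes u+u\otimes s~.$$
So the cokernel (\ref{coker}) is obtained from $\F_2[(I\times I)/G]$ by
identifying the basis element $s\otimes u$ with $u\otimes s$ and with
$s\otimes usu$. The result is $\F_2[\cA(G)]$, and every step is natural
in $G$. This is Theorem C.\hfill$\square$

\subsection{The dihedral groups}

The three relations which define $\cA(G)$ replace the product $su$ by a
conjugate, by its inverse and by its square.

Let $G=D_\infty$, generated by involutions $a,b$. The pairs $(s,u)$ for which
$su$ has finite order are those of the form $(s,s)$, $(s,1)$ or $(1,s)$. They
make up one class, because $(s,s)\sim(s,1)\sim(1,s)\sim(1,1)$. For any other
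pair $su=(ab)^{\pm j}$ with $j\geqslant1$, and the odd part of $j$ is an
invariant of the class. If $j$ is even then $u=vsv$, with $v$ the reflection
midway between $s$ and $u$, and the relation $(s,u)\sim(s,v)$ halves $j$. For
odd $j$ there is just one pair, up to conjugation and interchange. Sending
the first class to $1$ and the class of an odd $j$ to $x^j$, we find
$$\widehat L^{-1}(\Z[D_\infty])~\cong~
{\rm coker}(\psi^2-1:\F_2[x]\to\F_2[x])~.$$
The quotient by the constants is the group which Connolly and Ranicki
\cite{CR} obtained for ${\rm UNil}_2(\Z)$.

\begin{cor}
The assembly map $H^G_{-1}(X;\hL^{(0)})\to\widehat L^{-1}(\Z[G])$ is not
surjective in either of the following cases:
\begin{itemize}
\item[\rm(i)] $G$ contains $D_\infty$, and the isotropy groups of $X$ are
finite;
\item[\rm(ii)] $G$ is dihedral of order $2k$ with $k>1$ odd, and
$X^G=\emptyset$.
\end{itemize}
\end{cor}

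\begin{proof}
The spectra $\hL^{(0)}(\Z[H])$ have no homotopy below dimension $-1$. So the
image of the assembly map is generated by the images of the groups
$\widehat L^{-1}(\Z[H])=\F_2[\cA(H)]$, with $H$ an isotropy group of $X$. In
case (i) it misses the classes for which $su$ has infinite order. In case (ii)
it misses those for which $su$ has order $k$.
\end{proof}

\end{document}
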